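\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Cr}{C^{*}_{\mathrm{red}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Uoo}{\mathcal{U}_{00}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\HNN}{\operatorname{HNN}}

\begin{document}
\title{On the Isomorphism of Reduced $C^{*}$-Algebras of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the reduced $C^{*}$-algebras of non-elementary torsion-free hyperbolic groups of conformal dimension at most one. Two of them are isomorphic exactly when they have the same $K$-theory, that is, when the groups have the same integral homology. The class contains the free groups, the closed hyperbolic surface groups and all non-abelian hyperbolic limit groups. For example, the genus $g$ surface group has the same reduced $C^{*}$-algebra as the free product of the genus two surface group with $\F_{2g-4}$, and the one-ended group $\langle a,b,c\mid a^{2}b^{2}c^{3}\rangle$ has the same reduced $C^{*}$-algebra as $\F_{2}$. The proof integrates cocycles that come from the Gromov boundary, and uses the resulting automorphisms to replace each relation of the group by a noncommutative $2$-cell that depends only on a homology class.
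\end{abstract}
\maketitle

\section{Introduction.}

The reduced $C^{*}$-algebra of a free group remembers the rank, because $K_{1}(\Cr(\F_{n}))=\Z^{n}$ \cite{PV}. By OpenAI's theorem \cite{OpenAI}, the von Neumann algebra does not. Shlyakhtenko \cite{Shl} carried the method of \cite{OpenAI} over to the operator norm. He showed that $\Cr(\F_{n})$, $n\geq2$, is unchanged when free semicircular generators are adjoined, an operation that is invisible to $K$-theory. Together with the results of Hirshberg--Phillips \cite{HP} and Elliott--Li--Niu \cite{ELN} on reduced free products of nuclear algebras, this suggests that $K$-theory may be a complete invariant on large classes of non-nuclear $C^{*}$-algebras.

All of these results concern free products. They do not reach the simplest torsion-free hyperbolic groups that are not free, namely the surface groups. The von Neumann algebra of a closed orientable hyperbolic surface group is a free group factor \cite{ShlFuchsian}. The proof makes a commutator into a free generator. That step has no $C^{*}$-algebraic counterpart, since a commutator has trivial class in $K_{1}$.

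In this paper we show that $K$-theory is nevertheless the only obstruction, for surface groups and for a much larger class. Conformal dimension will always mean the Ahlfors regular conformal dimension of the Gromov boundary.

\begin{thm}\label{thm:main}
Let $\Gamma$ and $\Lambda$ be non-elementary torsion-free hyperbolic groups of conformal dimension at most one. The following conditions are equivalent:
\begin{enumerate}
\item $\Cr(\Gamma)\cong\Cr(\Lambda)$.
\item $K_{j}(\Cr(\Gamma))\cong K_{j}(\Cr(\Lambda))$ for $j=0,1$.
\item $H_{j}(\Gamma,\Z)\cong H_{j}(\Lambda,\Z)$ for $j=1,2$.
\end{enumerate}
\end{thm}

These are exactly the non-elementary torsion-free hyperbolic groups that can be assembled from the trivial group by amalgams and HNN extensions over cyclic subgroups (see \S\ref{sub:hier}). Write $\Sigma_{g}$ for the closed orientable surface of genus $g$. We obtain (see \S\ref{sec:classification}):
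\begin{itemize}
\item $\Cr(\pi_{1}\Sigma_{g})\cong\Cr(\pi_{1}\Sigma_{2}*\F_{2g-4})$ for every $g\geq2$.
\item $\Cr(\F_{n}*_{u=v}\F_{m})\cong\Cr(\pi_{1}\Sigma_{g})$ whenever $n+m=2g$ and $u,v$ are nontrivial elements of the commutator subgroups that are not proper powers.
\item $\Cr(\langle a,b,c\mid a^{2}b^{2}c^{3}\rangle)\cong\Cr(\F_{2})$, although the group on the left is one-ended.
\item The reduced $C^{*}$-algebras of non-abelian hyperbolic limit groups are classified by the homology of the groups.
\end{itemize}
Thus the reduced $C^{*}$-algebra of a torsion-free hyperbolic group does not detect freeness, the number of ends, the homeomorphism type of the boundary, or Poincar\'e duality. As far as we know, these are the first examples of non-isomorphic torsion-free hyperbolic groups with isomorphic reduced $C^{*}$-algebras.

\subsection{Cyclic hierarchies}\label{sub:hier}

\begin{defn}
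Let $\mathscr{H}$ be the smallest class of torsion-free hyperbolic groups that contains the trivial group and has the following property. If a torsion-free hyperbolic group is an amalgam or HNN extension of groups in $\mathscr{H}$ over a trivial or infinite cyclic subgroup, then it belongs to $\mathscr{H}$.
\end{defn}

By the theorem of Carrasco and Mackay \cite[Theorem 1.1 and Corollary 1.2]{CM}, a non-elementary torsion-free hyperbolic group belongs to $\mathscr{H}$ if and only if its conformal dimension is at most one. Free groups and hyperbolic surface groups belong to $\mathscr{H}$, as do hyperbolic limit groups \cite{Sela}.

In a torsion-free hyperbolic group, centralizers of nontrivial elements are cyclic and there are no Baumslag--Solitar subgroups. It follows that a nontrivial splitting over $\Z$ has one of two forms.
\begin{enumerate}
\item[(A)] $\Gamma=\Gamma_{1}*_{u=v}\Gamma_{2}$, where $\Gamma_{1}$ is non-elementary and $\langle u\rangle$ is maximal cyclic in $\Gamma_{1}$. Put $\Gamma_{0}=\Gamma_{1}*\Gamma_{2}$ and $r=vu^{-1}$.
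\item[(H)] $\Gamma=\langle\Gamma_{1},t\mid tut^{-1}=v\rangle$, where $\Gamma_{1}$ is non-elementary, $v$ is a power of $v_{0}$, and $\langle u\rangle,\langle v_{0}\rangle$ are non-conjugate maximal cyclic subgroups of $\Gamma_{1}$. Put $\Gamma_{0}=\Gamma_{1}*\langle t\rangle$ and $r=t^{-1}vtu^{-1}$.
\end{enumerate}
In both cases $\Gamma$ is the quotient of $\Gamma_{0}$ by the single relation $r$. By induction, each $\Gamma\in\mathscr{H}$ acquires a finite presentation, with one relator for each splitting over $\Z$. We call it \emph{hierarchical}. Its presentation complex is aspherical, being an iterated graph of aspherical spaces with $\pi_{1}$-injective edge maps.

\subsection{Conventions}

A \emph{tracial} $C^{*}$-algebra is a separable unital $C^{*}$-algebra with a fixed faithful tracial state $\tau$. All isomorphisms that we construct preserve $\tau$, and therefore extend to the generated von Neumann algebras. All free products are reduced. We write $Q=C^{*}(S_{1},S_{2},\dots)$ for the algebra of an infinite free semicircular system.

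For Haar unitaries $u\in A$ and $v\in B$, let $A*_{u=v}B$ be the $C^{*}$-algebra generated by $A$ and $B$ in the amalgamated free product of $W^{*}(A)$ and $W^{*}(B)$ over $W^{*}(u)=W^{*}(v)$. For Haar unitaries $u,v\in A$, let $\HNN(A;u,v)$ be generated by $A$ and the stable letter $t$, with $tut^{*}=v$, in the von Neumann algebraic HNN extension \cite{Ueda}. For group algebras these constructions give the reduced algebras of the corresponding groups. They are functorial for trace-preserving isomorphisms. When several of them are performed along subalgebras of the same algebra, their order does not matter.

Let $\Uoo(A)$ be the group generated by the unitaries $e^{ih}$ with $h=h^{*}\in A$ and $\tau(h)=0$. It is normal in $\mathcal{U}(A)$.

\begin{lem}\label{lem:null}
(1) Let $(u_{t})$ be a piecewise $C^{1}$ path of unitaries with $u_{0}=1$ and $\tau(u_{t}^{*}\dot{u}_{t})=0$. Then $u_{t}\in\Uoo(A)$. If the path stays within distance $1$ of the identity, then $\tau(\log u_{t})=0$.

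(2) If $F$ is a finitely generated free group, then $[F,F]\subset\Uoo(\Cr(F))$.
\end{lem}

\begin{proof}
Near the identity we have $\frac{d}{dt}\tau(\log u_{t})=\tau(u_{t}^{*}\dot{u}_{t})$. Subdividing the path gives (1).

For (2), we may assume that $F$ is non-abelian. Then $\Cr(F)$ has stable rank one \cite{DHR}, so unitaries with trivial $K_{1}$-class are homotopic to $1$ \cite{Rieffel}. Hence a commutator can be written as $\prod_{j}e^{ih_{j}}$. The de la Harpe--Skandalis determinant \cite{HS} vanishes on commutators, and $K_{0}(\Cr(F))=\Z[1]$ by \cite{PV}. So $\sum_{j}\tau(h_{j})\in2\pi\Z$, and we may replace each $h_{j}$ by $h_{j}-\tau(h_{j})$.
\end{proof}

\subsection{Results on free groups}

We use three results from \cite{Shl}.

\begin{thm}[Shlyakhtenko]\label{thm:shl}
\leavevmode
\begin{enumerate}
\item \cite[Proposition 1.2]{Shl} Let $A\subset B$ be tracial $C^{*}$-algebras. Suppose that for every finite $E\subset A$, every $\zeta\in B$ and every $\epsilon>0$, there is a trace-preserving automorphism $\theta$ of $B$ that moves $E$ by less than $\epsilon$ and satisfies $\operatorname{dist}(\zeta,\theta(A))<\epsilon$. Then there is a trace-preserving isomorphism $A\cong B$.
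\item \cite[Lemma 3.2]{Shl} Let $\F_{2}=\langle a,b\rangle$ and $\eta>0$. There are $w\in\F_{2}$ and $x\in\ell^{2}(\F_{2})$ with $\|x\|_{2}<\eta$, such that the cocycle defined by $c(a)=(1-a)x$, $c(b)=0$ satisfies $\|c(w)-\delta_{1}\|_{2}<\eta$.
\item \cite[Lemma 5.1 and Theorem 5.2]{Shl} Let $z_{j}\in A_{j}$, $j=1,2$, be Haar unitaries, and let $B=A_{1}*A_{2}*C^{*}(S_{1},\dots,S_{k})$. There is a unitary $U\in B$ such that $UA_{1}U^{*}$ and $A_{2}$ are free and generate $B$, and $S_{1},\dots,S_{k}\in C^{*}(Uz_{1}U^{*},z_{2})$.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}

The model for the argument is the classification of $2$-complexes up to stable homotopy. There one may deform attaching maps and slide cells over each other, until only an integer matrix remains. We construct isomorphisms that perform these operations on $C^{*}$-algebras.

In \S\ref{sec:flows}, a rapidly decaying cocycle $c:\Gamma\to\ell^{2}(\Gamma)$ and an element $h$ free from $\Gamma$ are turned into a flow of automorphisms. If $c(u)=\delta_{1}$, the flow sends $u$ to $e^{ith}u$. Flows of this kind, for finitely supported cocycles on free groups, are the engine of \cite{OpenAI,Shl}, and they go back to Voiculescu \cite{Voi}. On a one-ended group every finitely supported cocycle is a coboundary. Moreover, regluing an amalgam requires exact identities rather than approximate ones. So we have to integrate cocycles of infinite support. These are built in \S\ref{sec:cocycles} from Lipschitz functions on the boundary, following the correspondence of Bourdon and Pajot \cite{BP}. The new point is that the cocycle can be prescribed on any finite malnormal family of cyclic subgroups.

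In \S\ref{sec:cells} we introduce a \emph{cone}: a null-homotopic Haar unitary that can absorb any element of $\Uoo$ of a free factor. Two cones make a \emph{cell}. We show that $\Cr(\Gamma)*Q$ is obtained from a free group algebra by attaching one cell for each relator. In \S\ref{sec:absorption} we remove the free factor $Q$. Theorem \ref{thm:main} then follows in \S\ref{sec:classification} from the Smith normal form.

\section{Flows attached to rapidly decaying cocycles}\label{sec:flows}

Let $\Gamma$ be a hyperbolic group with word length $|\cdot|$. Let $H^{\infty}(\Gamma)$ be the space of functions $x$ with $\sum_{k}(1+|k|)^{q}|x(k)|^{2}<\infty$ for all $q$. By the rapid decay property \cite{Jol,dlH}, it is a subalgebra of $\Cr(\Gamma)$. A \emph{smooth cocycle} is a map $c$ from $\Gamma$ to the real-valued functions in $H^{\infty}(\Gamma)$ such that $c(gg')=c(g)+gc(g')$.

A self-adjoint element $h$ of a tracial $C^{*}$-algebra $D$ is \emph{admissible} if $\tau(h)=0$ and its law has a density that is positive and piecewise constant on an interval, and zero elsewhere. For $x\in\ell^{2}(\Gamma)$ put
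\[
x\#h=\sum_{k\in\Gamma}x(k)\,khk^{-1}\in\Cr(\Gamma)*D .
\]
The elements $khk^{-1}$ are free and centered. The free Khintchine inequality \cite{RX} therefore gives
\begin{equation}\label{eq:khin}
\|x\#h\|\leq3\|x\|_{2}\|h\| .
\end{equation}

\begin{prop}\label{prop:flow}
Let $c$ be a smooth cocycle and let $h\in D$ be admissible. There is a one-parameter group $(\alpha_{t})$ of trace-preserving automorphisms of $\Cr(\Gamma)*D$, fixing $D$ pointwise, such that
\[
\frac{d}{dt}\alpha_{t}(g)=i\,\alpha_{t}\bigl(c(g)\#h\bigr)\,\alpha_{t}(g)\qquad(g\in\Gamma),
\]
the derivative being taken in norm.
\end{prop}

\begin{proof}
The algebra $\Cr(\Gamma)*D$ is the amalgam of $B=\Cr(\Gamma)*C^{*}(h)$ and $D$ over $C^{*}(h)$. So we may assume that $D=C^{*}(h)$.

\emph{A smooth subalgebra.} Let $p_{0},p_{1},\dots$ be the orthonormal polynomials in $h$. The words
\begin{equation}\label{eq:word}
g_{0}\,p_{m_{1}}\,g_{1}\cdots p_{m_{l}}\,g_{l},\qquad m_{j}\geq1,\quad g_{j}\neq1\text{ for }0<j<l,
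\end{equation}
form an orthonormal basis of $L^{2}(B)$. Give such a word the length $\sum|g_{j}|+\sum m_{j}$. Let $P_{n}$ project onto the words of length $n$, and put $N=\sum(n+1)P_{n}$.

The density of $h$ is bounded below on its support, so $\|p(h)\|\leq C(1+\deg p)\|p(h)\|_{2}$ for every polynomial $p$. The Khintchine inequality of Ricard and Xu \cite{RX} has the following consequence. If the letters are taken from subspaces on which $\|\cdot\|\leq K\|\cdot\|_{2}$, then a linear combination $x$ of reduced words with $d$ letters satisfies $\|x\|\leq C(d+1)K\|x\|_{2}$. With the rapid decay of $\Gamma$, this gives $\|x\|\leq C\|N^{k_{0}}x\|_{2}$ for some $k_{0}$. Length is subadditive under products. Hence $B^{\infty}=\bigcap_{k}\operatorname{Dom}N^{k}$ is a dense Fr\'echet $*$-subalgebra of $B$ with continuous multiplication.

\emph{The derivation.} By the cocycle identity, the formulas
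\[
\partial g=i\,(c(g)\#h)\,g=i\sum_{k}c(g)(k)\;k\,h\,k^{-1}g,\qquad\partial h=0
\]
define a $*$-derivation from the algebraic free product into $B^{\infty}$. Applied to the word (\ref{eq:word}), it inserts $h$ into one of the letters $g_{j}$. Let $iK$ be the part in which the resulting word is reduced. In the other terms, $h$ is adjacent to some $p_{m_{j}}$. The two ways in which this can happen have total coefficient
\[
\lambda_{j}=c(g_{j-1})(g_{j-1})+c(g_{j})(1)=c(g_{j-1}g_{j})(g_{j-1}).
\]
Split $hp_{m_{j}}$ into its centered part and the scalar $\tau(hp_{m_{j}})$. The centered parts define an operator $iM$ with $M$ symmetric. The scalar part deletes $p_{m_{j}}$ and merges $g_{j-1}$ with $g_{j}$. Since $\lambda_{j}=0$ when $g_{j-1}g_{j}=1$, no further cancellation occurs, and these terms add up to $iK^{*}$. Thus
\[
\partial=i(K+M+K^{*})
\]
is skew-symmetric.

\emph{Estimates.} Write $g=s_{1}\cdots s_{n}$ as a geodesic word, and put $k_{j}=(s_{1}\cdots s_{j-1})^{-1}k$. Then $c(g)(k)=\sum_{j}c(s_{j})(k_{j})$. At most $2R+1$ indices satisfy $|k_{j}|\leq R$, so $\sum_{j}(1+|k_{j}|)^{-3}\leq C$. In particular $|c(g)(k)|\leq C$. The excess $\operatorname{ex}(k)=|k|+|k^{-1}g|-|g|$ is at most $2|k_{j}|$ for every $j$. By Cauchy--Schwarz, for every $q\geq0$,
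\[
\sum_{k}(1+\operatorname{ex}(k))^{q}|c(g)(k)|^{2}\leq C_{q}\sum_{j}\sum_{k}(1+|k_{j}|)^{q+3}|c(s_{j})(k_{j})|^{2}\leq C'_{q}|g| .
\]
Let $K_{r}$ be the part of $K$ that raises length by $r+1$; it corresponds to $\operatorname{ex}(k)=r$. An output word of length $n+r+1$ arises from at most $n+r+1$ insertions. A second application of Cauchy--Schwarz gives
\[
\|K_{r}P_{n}\|^{2}\leq C_{q}(1+r)^{-q}\,n\,(n+r+1).
\]
The operator $M$ changes length by at most one, and $\|MP_{n}\|\leq Cn$ since the $\lambda_{j}$ are bounded. Therefore $\partial=\sum_{r\in\Z}\partial_{r}$, where $\partial_{r}$ shifts length by $r$ and
\[
\|\partial_{r}N^{-1}\|\leq C_{q}(1+|r|)^{-q}\qquad\text{for all }q .
\]
It follows that $\partial$ extends to a continuous derivation of $B^{\infty}$. On the range of $P_{n}$, the commutator $[N^{2k},\partial_{r}]$ equals $((n+1+r)^{2k}-(n+1)^{2k})\partial_{r}$. Hence
\begin{equation}\label{eq:energy}
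|\operatorname{Re}\langle N^{2k}x,\partial x\rangle|=\tfrac{1}{2}|\langle[N^{2k},\partial]x,x\rangle|\leq C_{k}\|N^{k}x\|_{2}^{2}.
\end{equation}

\emph{Integration.} Let $\partial^{L}$ be the compression of $\partial$ to the words of length at most $L$. For $x\in B^{\infty}$, let $x_{t}^{L}$ be the result of applying $e^{t\partial^{L}}$ to the truncation of $x$. By (\ref{eq:energy}), $\|N^{k}x_{t}^{L}\|_{2}\leq e^{C_{k}|t|}\|N^{k}x\|_{2}$, uniformly in $L$. These bounds and skew-symmetry show that $x^{L}_{t}$ is Cauchy in $L^{2}$ as $L\to\infty$, and then in $B^{\infty}$. The limit $\alpha_{t}(x)$ is the unique solution of $\dot{x}_{t}=\partial x_{t}$ in $B^{\infty}$ with initial value $x$. So $(\alpha_{t})$ is a group of continuous $*$-preserving operators on $B^{\infty}$, isometric in $L^{2}$ and fixing $1$ and $h$.

By the Leibniz rule, $\alpha_{-t}(\alpha_{t}(x)\alpha_{t}(y))$ is constant in $t$, so $\alpha_{t}$ is multiplicative. It preserves $\tau$, and hence the operator norm. Therefore it extends to an automorphism of $B$.
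\end{proof}

\begin{cor}\label{cor:flow}
The flow has the following properties.
\begin{enumerate}
\item For $g\in\Gamma$ we have $\alpha_{t}(g)\in\Uoo\cdot g$ and $\|\alpha_{t}(g)-g\|\leq3|t|\|c(g)\|_{2}\|h\|$.
\item For $u\in\Gamma$ we have $\|\alpha_{t}(u)-e^{ith}u\|\leq3|t|\|c(u)-\delta_{1}\|_{2}\|h\|$.
\item If $c(v)=(1-v)x$ with $x\in\ell^{2}(\Gamma)$ real, then $\alpha_{t}(v)=U_{t}vU_{t}^{*}$ for some $U_{t}\in\Uoo$ with $\|U_{t}-1\|\leq3|t|\|x\|_{2}\|h\|$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from (\ref{eq:khin}) and Lemma \ref{lem:null}(1). For (2), differentiate $e^{-ith}\alpha_{t}(u)$. In (3) we have $(c(v)\#h)v=[x\#h,v]$, so we take the solution of $\dot{U}_{t}=i\alpha_{t}(x\#h)U_{t}$ with $U_{0}=1$.
\end{proof}

\section{Constructing cocycles with prescribed periods}\label{sec:cocycles}

\begin{prop}\label{prop:periods}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group of conformal dimension less than two. Let $w_{0},\dots,w_{m}$ generate pairwise non-conjugate maximal cyclic subgroups. There are a smooth cocycle $c$ and real $x_{1},\dots,x_{m}\in H^{\infty}(\Gamma)$ with
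\[
c(w_{0})=\delta_{1},\qquad c(w_{j})=(1-w_{j})x_{j}\quad(1\leq j\leq m).
\]
\end{prop}

The cocycle will be the gradient of a function on $\Gamma$. Its period along a coset of $\langle w_{j}\rangle$ is the difference between the limits of the function at the two ends of the coset. We correct the periods by bump functions that are spread over many scales. A correction then disturbs only cosets that lie further from the identity, and only by a small amount.

\begin{proof}
\emph{Step 1: an operator on the group.} Fix an Ahlfors $q$-regular metric $d$ on $\partial\Gamma$, with $q<2$, that is quasisymmetric to a visual metric. Write $(\cdot|\cdot)$ for the Gromov product at $1$. For $g\in\Gamma$ choose $\xi_{g}\in\partial\Gamma$ with $(\xi_{g}|g)\geq|g|-C$. Let $r_{g}$ be the $d$-diameter of the shadow $\{\xi:(\xi|g)\geq|g|-C\}$, where $C$ is a large fixed constant. For a constant $L$, write $k\preceq g$ if $(k|g)\geq|k|-L$.

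The boundary is uniformly perfect, so the quasisymmetry has a power-type distortion function \cite[Chapter 11]{Hei}. This gives the following standard facts, with constants depending on $L$.
\begin{enumerate}
\item[(a)] A bound on $d(\xi,\xi_{g})/r_{g}$ is equivalent to a bound on $|g|-(\xi|g)$. If $g,g'$ are at bounded distance, then $r_{g}\asymp r_{g'}$.
\item[(b)] If $k\preceq g$, then $r_{g}\leq Ce^{-\gamma(|g|-|k|)}r_{k}$, for some $\gamma>0$.
\end{enumerate}
By (a), the $d$-balls $B(\xi_{g},r_{g})$ with $|g|=n$ have bounded overlap, and those with $k\preceq g$ lie in $B(\xi_{k},Cr_{k})$. Ahlfors regularity bounds the sum of their $r_{g}^{q}$ by $Cr_{k}^{q}$. With (b), this yields
\[
\sum_{|g|=n,\ k\preceq g}(r_{g}/r_{k})^{2}\leq Ce^{-\gamma(2-q)(n-|k|)} .
\]
Put $T(g,k)=r_{g}/r_{k}$ if $k\preceq g$, and $T(g,k)=0$ otherwise. For each $g$, only boundedly many $k\preceq g$ have a given length. So the block of $T$ from the sphere of radius $n'$ to the sphere of radius $n$ has norm at most $Ce^{-\gamma(2-q)(n-n')/2}$, and it vanishes if $n<n'-L$. Hence $T$ is bounded for the norms
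\[
\|x\|_{\sigma}^{2}=\sum_{g}e^{2\sigma|g|}|x(g)|^{2},
\]
uniformly for $\sigma$ in some interval $[0,\sigma_{0}]$.

\emph{Step 2: bump functions.} Let $\mathcal{A}=\bigsqcup_{j}\Gamma/\langle w_{j}\rangle$. For $\alpha=g\langle w_{j}\rangle$, let $\alpha^{\pm}=\lim gw_{j}^{\pm n}\in\partial\Gamma$, and let $g_{\alpha}$ be a shortest element of $\alpha$. For $f:\Gamma\to\mathbb{R}$, put $|\nabla f|(g)=\max_{s}|f(gs)-f(g)|$, where $s$ runs over the generators and their inverses. If $\||\nabla f|\|_{\sigma}<\infty$ for some $\sigma>0$, the period
\[
\Pi f(\alpha)=\sum_{n\in\Z}\bigl(f(gw_{j}^{n+1})-f(gw_{j}^{n})\bigr)
\]
converges absolutely and is continuous for this seminorm.

For $n\geq0$ let $k=k_{\alpha,n}=g_{\alpha}w_{j}^{n}$. This point lies at bounded distance from a ray from $1$ to $\alpha^{+}$, and $n/C-C\leq|k|-|g_{\alpha}|\leq Cn$. Define
\[
\psi(\xi)=\bigl(1-d(\xi,\alpha^{+})/r_{k}\bigr)_{+},\qquad f_{\alpha,n}(g)=\begin{cases}\psi(\xi_{g})&|g|\geq|k|,\\0&|g|<|k|.\end{cases}
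\]
By (a), if $L$ is large enough, then
\begin{equation}\label{eq:grad}
|\nabla f_{\alpha,n}|(g)\leq C\,T(g,k_{\alpha,n}).
\end{equation}
Also $\Pi f_{\alpha,n}(\beta)=\psi(\beta^{+})-\psi(\beta^{-})$. We claim that there is $n_{0}$ such that for all $n\geq n_{0}$,
\begin{equation}\label{eq:per}
\Pi f_{\alpha,n}(\alpha)=1,\qquad|\Pi f_{\alpha,n}(\beta)|\leq C\,T(g_{\beta},k_{\alpha,n})\quad(\beta\neq\alpha).
\end{equation}

The first identity holds because $(\alpha^{+}|\alpha^{-})\leq|g_{\alpha}|+C$, so that $\psi(\alpha^{-})=0$ for large $n$. Now suppose that $\psi$ is nonzero at an endpoint of $\beta\neq\alpha$. The rays from $1$ to that endpoint and to $\alpha^{+}$ stay close up to distance $|k|-C$. Beyond distance $\max(|g_{\alpha}|,|g_{\beta}|)$ they follow the cosets $\beta$ and $\alpha$. The subgroups $\langle w_{j}\rangle$ form a malnormal family, so two distinct cosets can stay close only for a bounded length. Therefore
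\[
|k|-\max(|g_{\alpha}|,|g_{\beta}|)\leq L_{0}
\]
for a constant $L_{0}$. For large $n$ this forces $|g_{\beta}|\geq|k|-L_{0}$. Then $k\preceq g_{\beta}$, after enlarging $L$. Since $d(\beta^{+},\beta^{-})\leq Cr_{g_{\beta}}$ and $\psi$ is $r_{k}^{-1}$-Lipschitz, the claim follows.

\emph{Step 3: solving for the periods.} Weight $\ell^{2}(\mathcal{A})$ by $e^{2\sigma|g_{\alpha}|}$. For $\ell\geq1$ and a real function $\rho$ on $\mathcal{A}$, put
\[
F\rho=\sum_{\alpha}\rho(\alpha)\,\frac{1}{\ell}\sum_{n=n_{0}}^{n_{0}+\ell-1}f_{\alpha,n} .
\]
The sum is finite at each point of $\Gamma$. The maps $(\alpha,n)\mapsto k_{\alpha,n}$ and $\beta\mapsto g_{\beta}$ are at most $(m+1)$-to-one. Thus (\ref{eq:grad}), (\ref{eq:per}) and Step 1 give
\[
\bigl\||\nabla F\rho|\bigr\|_{\sigma}+\|\Pi F\rho-\rho\|_{\sigma}\leq C\ell^{-1/2}e^{C\sigma\ell}\|\rho\|_{\sigma},
\]
with $C$ independent of $\ell$ and of $\sigma\in(0,\sigma_{0}]$. Choose $\ell$ large and then $\sigma$ small, so that the factor on the right is less than $1/2$. Then $\Pi F$ is invertible. We obtain $f$ with $\||\nabla f|\|_{\sigma}<\infty$ whose period is $1$ on the coset $\langle w_{0}\rangle$ and $0$ on every other element of $\mathcal{A}$.

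\emph{Step 4: the cocycle.} The formula $c(g)(k)=f(k^{-1}g)-f(k^{-1})$ defines a smooth cocycle. The sum of $c(w_{j})$ over $\langle w_{j}\rangle k$ is the period of $f$ on $k^{-1}\langle w_{j}\rangle$. So each of the functions $c(w_{0})-\delta_{1},c(w_{1}),\dots,c(w_{m})$ sums to zero over every right coset of the corresponding subgroup $\langle w\rangle$. For such a function $y$, put
\[
x(k)=\sum_{n\geq0}y(w^{-n}k)=-\sum_{n>0}y(w^{n}k).
\]
Then $y=(1-w)x$. For each $k$, in one of the two sums the $n$-th argument has length at least $|k|+n/C-C$. Hence $\|x\|_{\sigma}\leq C\|y\|_{\sigma}$, and $x\in H^{\infty}(\Gamma)$. Subtracting from $c$ the coboundary of the function $x$ that belongs to $w_{0}$ finishes the proof.
\end{proof}

\section{Cones and cells}\label{sec:cells}

\begin{defn}
The \emph{cone} is $\Cone=C^{*}(X,Y)$, where $X,Y$ are free and uniformly distributed on $[-1,1]$, together with the unitaries
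\[
x=e^{i\pi X},\qquad y=e^{i\pi Y},\qquad z=xy .
\]
\end{defn}

The elements $x,y$ are free Haar unitaries, and $z$ is a Haar unitary in $\Uoo(\Cone)$. A monotone change of variables gives $\Cone\cong C^{*}(S_{1},S_{2})$, so $Q*\Cone\cong Q*Q\cong Q$. The automorphism $X\mapsto-Y$, $Y\mapsto-X$ sends $z$ to $z^{-1}$.

\subsection{Absorbing null-homotopic unitaries}

\begin{prop}\label{prop:cone}
Let $D=D_{0}*Q$ be a tracial $C^{*}$-algebra and let $\kappa\in\Uoo(D)$. There is a trace-preserving automorphism of $\Cone*D$ that fixes $D$ pointwise and sends $z$ to $\kappa z$. There is also one that sends $z$ to $z\kappa$.
\end{prop}

\begin{proof}
The second assertion follows from the first by the symmetry $z\mapsto z^{-1}$. Let $G$ be the group of trace-preserving automorphisms of $\Cone*D$ that fix $D$. For $\gamma\in G$ put
\[
|\gamma|=\max(\|\gamma(X)-X\|,\|\gamma(Y)-Y\|).
\]
This function is subadditive, and $|\gamma^{-1}|=|\gamma|$. If $|\gamma|$ is small enough, then $\gamma$ nearly fixes any given finite set. The unitaries $\kappa\in D$ with $\kappa z\in G\cdot z$ form a group. So it suffices to treat $\kappa=e^{ih}$ with $\tau(h)=0$.

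\emph{Step 1: admissible $h$.} Apply Proposition \ref{prop:periods} to the elements $xy,x,y$ of $\F_{2}=\langle x,y\rangle$. By Corollary \ref{cor:flow}, the time-one flow is an automorphism $\gamma$ of $C^{*}(x,y)*D$ with $\gamma(z)=e^{ih}z$. It conjugates each of $x$ and $y$ by a unitary within $C\|h\|$ of $1$. Since $W^{*}(X)=W^{*}(x)$ and $W^{*}(Y)=W^{*}(y)$, its normal extension conjugates $X$ and $Y$ by the same unitaries. The same applies to $\gamma^{-1}$. Thus $\gamma\in G$ and $|\gamma|\leq C\|h\|$. This step is valid for every $D$.

\emph{Step 2: approximation.} Let $h\in D$ be nonzero and self-adjoint with $\tau(h)=0$, and let $\epsilon>0$. We claim that there are $\gamma\in G$ and $\kappa'\in\mathcal{U}(D)$ such that
\begin{equation}\label{eq:approx}
\gamma(z)=\kappa'z,\qquad|\gamma|\leq C\|h\|,\qquad\kappa'^{-1}e^{ih}=e^{ih'}\quad\text{with }\tau(h')=0,\ \|h'\|<\epsilon .
\end{equation}

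Approximate $h$ by a self-adjoint element $h_{1}$ of trace zero that involves only finitely many generators of $Q$. Choose a semicircular $S\in Q$ free from $h_{1}$, with $\|S\|_{2}=3\|h_{1}\|$. By Biane's description of free convolution with a semicircular law \cite{Biane}, the law of $h_{1}+S$ has a density, and its support is a homeomorphic image of the closure of
\[
\bigl\{s\in\mathbb{R}:\textstyle\int(s-s')^{-2}\,d\mu(s')>\|S\|_{2}^{-2}\bigr\},
\]
where $\mu$ is the law of $h_{1}$. This set contains $[-\|h_{1}\|,\|h_{1}\|]$, and the integral is monotone on either side of that interval. So the support is an interval.

A self-adjoint element of trace zero with an atomless law and connected spectrum is a norm limit of admissible elements. To see this, replace its quantile function by a piecewise linear interpolation and subtract the trace. Choose admissible $k_{1}$ and $k_{2}$ close to $h_{1}+S$ and $-S$, respectively, and put $\kappa'=(e^{ik_{1}/n}e^{ik_{2}/n})^{n}$. By Step 1 there is $\gamma\in G$ with $\gamma(z)=\kappa'z$ and $|\gamma|\leq C(\|k_{1}\|+\|k_{2}\|)\leq C'\|h\|$. For large $n$, the natural piecewise smooth path from $1$ to $\kappa'$ is uniformly close to $(e^{ith})_{0\leq t\leq1}$, by the Lie product formula. Both paths have logarithmic derivative of trace zero. Lemma \ref{lem:null}(1) gives (\ref{eq:approx}).

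\emph{Step 3: back and forth.} We use the successive approximation argument familiar from \cite{Effros}. We construct $\alpha_{n},\beta_{n}\in G$ and unitaries $\kappa_{n},\lambda_{n}\in D$ with
\[
\alpha_{n}(z)=\kappa_{n}z,\qquad\beta_{n}(\kappa z)=\lambda_{n}z,\qquad\kappa_{n}^{-1}\lambda_{n}=e^{ih_{n}},\qquad\tau(h_{n})=0 .
\]
Start with $\alpha_{0}=\beta_{0}=\mathrm{id}$ and $h_{0}=h$. For even $n$, apply (\ref{eq:approx}) to $h_{n}$, and put $\alpha_{n+1}=\gamma\alpha_{n}$ and $\beta_{n+1}=\beta_{n}$. Choose $\epsilon<2^{-n}$ so small that every element of $G$ of size at most $C\epsilon$ moves $X$, $Y$, $\beta_{n}(X)$ and $\beta_{n}(Y)$ by less than $2^{-n}$. For odd $n$, do the same with $-h_{n}$, exchanging the roles of $\alpha$ and $\beta$.

By these choices, the sequences $\alpha_{n}^{\pm1}$ and $\beta_{n}^{\pm1}$ are Cauchy at $X$ and $Y$. So $\alpha_{n}\to\alpha$ and $\beta_{n}\to\beta$ pointwise, with $\alpha,\beta\in G$. Since $h_{n}\to0$, we have $\alpha(z)=\beta(\kappa z)$. The automorphism $\beta^{-1}\alpha$ is as required.
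\end{proof}

\subsection{Attaching cells}

\begin{defn}
For a Haar unitary $\omega\in A$, let $A\langle\omega\rangle=A*_{\omega=z}\Cone$ be the result of attaching a cone along $\omega$. For an arbitrary unitary $\omega\in A$, let $\zeta$ be a Haar unitary free from $A$. We say that
\[
A[\omega]=(A*C^{*}(\zeta))\langle\zeta\rangle\langle\zeta\omega\rangle=(A*\Cone)\langle z\omega\rangle
\]
is obtained by \emph{attaching a cell} along $\omega$.
\end{defn}

\begin{lem}\label{lem:cells}
Each of the following isomorphisms is the identity on $A$.
\begin{enumerate}
\item If $A=A_{0}*Q$ and $\omega'\in\Uoo(A)\,\omega$, then $A[\omega]\cong A[\omega']$.
\item If $\omega$ is a Haar unitary, then $A\langle\omega\rangle*\Cone\cong A[\omega]$.
\item $A[\omega]\cong A[\omega^{-1}]$. Moreover, $\omega\in\Uoo(A[\omega])$.
\item If $a$ is a Haar unitary free from $A$, then $(A*C^{*}(a))[a]\cong A*\Cone*\Cone$.
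\end{enumerate}
\end{lem}

\begin{proof}
For (1), Proposition \ref{prop:cone} gives an automorphism of $A*\Cone$ that sends $z\omega$ to $z\omega'$.

For (2), let $(\Cone_{1},z_{1})$ be a second cone. Apply Step 1 of the preceding proof twice, with $D=\Cone_{1}$. This gives an automorphism of $\Cone*\Cone_{1}$ sending $z$ to $z_{1}^{-1}z$. Hence
\[
A\langle\omega\rangle*\Cone_{1}=A*_{\omega=z}(\Cone*\Cone_{1})\cong A*_{\omega=z_{1}^{-1}z}(\Cone*\Cone_{1}).
\]
The last algebra is obtained by attaching cones along $z_{1}$ and $z$ to $A*_{\omega=z_{1}^{-1}z}C^{*}(z,z_{1})$. That amalgam is $A*C^{*}(z_{1})$, with $z=z_{1}\omega$. So the result is $A[\omega]$.

For (3), note that $\zeta\omega$ is again a Haar unitary free from $A$. Using it in place of $\zeta$ exchanges the two cones and replaces $\omega$ by $\omega^{-1}$. Both $\zeta$ and $\zeta\omega$ lie in $\Uoo(A[\omega])$, so $\omega$ does too.

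For (4), the unitaries $\zeta$ and $\zeta a$ are free Haar generators of $C^{*}(a,\zeta)$.
\end{proof}

\subsection{The stable model}

For words $r_{1},\dots,r_{m}\in\F_{n}=\langle a_{1},\dots,a_{n}\rangle$, put
\[
\mathcal{M}(n;r_{1},\dots,r_{m})=(\Cr(\F_{n})*Q)[r_{1}]\cdots[r_{m}].
\]
The order of the cells is irrelevant, and $Q$ is a free factor of this algebra.

\begin{thm}\label{thm:model}
Let $\langle a_{1},\dots,a_{n}\mid r_{1},\dots,r_{m}\rangle$ be a hierarchical presentation of $\Gamma\in\mathscr{H}$. There is a trace-preserving isomorphism
\[
\Phi:\Cr(\Gamma)*Q\longrightarrow\mathcal{M}(n;r_{1},\dots,r_{m})\qquad\text{with}\quad\Phi(a_{j})\in\Uoo\cdot a_{j}\ \text{ for all }j.
\]
\end{thm}

\begin{proof}
The statement is clear for the trivial group and for $\Z$. It passes to free products, since $Q*Q\cong Q$. So we may assume that $\Gamma$ has the form (A) or (H), and that the statement holds for $\Gamma_{0}$.

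Apply Proposition \ref{prop:periods} in $\Gamma_{1}$ to $u$ in case (A), and to $u,v_{0}$ in case (H). Compose the time-one flows for $h=\pi X$ and $h=\pi Y$. By Corollary \ref{cor:flow}, we obtain an automorphism $\alpha$ of $B=\Cr(\Gamma_{1})*\Cone$ with
\[
\alpha(u)=zu,\qquad\alpha(g)\in\Uoo\cdot g\quad(g\in\Gamma_{1}).
\]
In case (H) we also have $\alpha(v)=UvU^{*}$ with $U\in\Uoo$.

In case (A), the map $\alpha*\mathrm{id}$ gives
\[
\Cr(\Gamma)*\Cone=B*_{u=v}\Cr(\Gamma_{2})\cong B*_{zu=v}\Cr(\Gamma_{2}).
\]
In case (H), the map $\alpha$, extended by $t\mapsto Ut$, gives
\[
\Cr(\Gamma)*\Cone=\HNN(B;u,v)\cong\HNN(B;zu,v).
\]
Now $B=\Cr(\Gamma_{1}*\langle z\rangle)\langle z\rangle$, and we may attach this cone last. At the level of groups, the new relation $zu=v$, or $tzut^{-1}=v$, merely says that $z=r$. It eliminates the generator $z$ and leaves the group $\Gamma_{0}$. Hence in both cases
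\[
\Cr(\Gamma)*\Cone\cong\Cr(\Gamma_{0})\langle r\rangle,
\]
and each generator is sent to itself modulo $\Uoo$.

Take the free product with $\Cone*Q$ and apply Lemma \ref{lem:cells}(2). This gives $\Cr(\Gamma)*Q\cong(\Cr(\Gamma_{0})*Q)[r]$. Let $\Phi_{0}:\Cr(\Gamma_{0})*Q\to\mathcal{M}_{0}$ be the isomorphism for $\Gamma_{0}$. It carries the last algebra to $\mathcal{M}_{0}[\Phi_{0}(r)]$. Let $r_{m}$ be the word that represents $r$ in the presentation. Since $\Uoo$ is normal, $\Phi_{0}(r)\in\Uoo\cdot r_{m}$. By Lemma \ref{lem:cells}(1), $\mathcal{M}_{0}[\Phi_{0}(r)]\cong\mathcal{M}_{0}[r_{m}]$. Every isomorphism in this chain preserves the generators modulo $\Uoo$.
\end{proof}

\section{Absorbing a semicircular system}\label{sec:absorption}

For a free product of two infinite groups, absorption of $Q$ is proved in \cite{Shl}. We need it for one-ended groups as well. Throughout this section, $\Gamma\in\mathscr{H}$ is non-elementary, with hierarchical presentation $\langle a_{1},\dots,a_{n}\mid r_{1},\dots,r_{m}\rangle$. Identify a cocycle $c:\Gamma\to\ell^{2}(\Gamma)$ with the column $(c(a_{j}))_{j}$. The cocycles then form the kernel of the Fox Jacobian $J\in M_{m\times n}(\Z\Gamma)$, acting on $\ell^{2}(\Gamma)^{n}$.

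\begin{lem}\label{lem:dense}
Smooth cocycles are dense among the real cocycles $\Gamma\to\ell^{2}(\Gamma)$.
\end{lem}

\begin{proof}
We show by induction on the hierarchy that $J$ has a real right inverse $\Sigma$ over $H^{\infty}(\Gamma)$. The property passes to free products, because $H^{\infty}(\Gamma_{j})\subset H^{\infty}(\Gamma)$. In cases (A) and (H), the old rows are right invertible by induction. It then suffices to find a column over $H^{\infty}(\Gamma)$ that is killed by the old rows and takes the value $-\delta_{1}$ on $r$.

Take the smooth cocycle $c$ on $\Gamma_{1}$ with $c(u)=\delta_{1}$ given by Proposition \ref{prop:periods}. In case (A), extend it by zero on $\Gamma_{2}$. In case (H) we may assume that $c(v)=(1-v)x$, and we put $c(t)=x$; then $c(t^{-1}vt)=0$. In both cases $c(r)=-\delta_{1}$.

The operator $1-\Sigma J$ is a bounded idempotent onto $\ker J$, and it preserves $H^{\infty}(\Gamma)^{n}$. The lemma follows.
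\end{proof}

\begin{lem}\label{lem:small}
For every $\epsilon>0$, there are $w\in\Gamma\cap\Uoo(\Cr(\Gamma))$ and a smooth cocycle $c$ with
\[
\max_{j}\|c(a_{j})\|_{2}<\epsilon,\qquad\|c(w)-\delta_{1}\|_{2}<\epsilon .
\]
\end{lem}

\begin{proof}
Choose a subgroup $F\cong\F_{2}$ of $\Gamma$. The group $[F,F]$ is non-elementary. So it contains elements $a,b$ that lie in non-conjugate maximal cyclic subgroups of $\Gamma$. They do not commute, and hence they freely generate a subgroup of $F$. By Lemma \ref{lem:null}(2), $\langle a,b\rangle\subset\Uoo(\Cr(\Gamma))$.

Let $Z\subset\ell^{2}(\Gamma)^{n}$ be the space of cocycles that vanish at $b$. Apply Proposition \ref{prop:periods} to the roots of $a$ and $b$, and subtract a coboundary. This gives an element of $Z$ that is unbounded on $\langle a\rangle$. Thus the evaluation map $E:Z\to\ell^{2}(\Gamma)$, $E(c)=c(a)$, is nonzero.

The group $\Gamma$ is locally indicable. This follows by induction from Howie's theorem \cite{Howie} that a torsion-free one-relator product of locally indicable groups is locally indicable. By \cite{JL}, kernels of matrices over $\Z\Gamma$ therefore have integer von Neumann dimension. Both $Z$ and $\ker E$ are such kernels, so $E$ has dense range. Consequently $y=EE^{*}\in L(\Gamma)$ is positive and injective. For $x\in\ell^{2}(\Gamma)$, the cocycle $c=E^{*}x$ satisfies
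\[
\|c(a_{j})\|_{2}\leq\|E\|\|x\|_{2},\qquad c(w)=T_{w}\,yx\quad(w\in\langle a,b\rangle),
\]
where $T_{w}$ is the Fox derivative of $w$ with respect to $a$.

For $T\in L(\Gamma)$ put
\[
\Theta(T)=\min_{x}\bigl(\|x\|_{2}^{2}+\|Tx-\delta_{1}\|_{2}^{2}\bigr)=\tau\bigl((1+TT^{*})^{-1}\bigr).
\]
By Theorem \ref{thm:shl}(2), the infimum of $\Theta(T_{w})$ over $w\in\langle a,b\rangle$ is zero. For $0<s\leq1$ let $p=1_{[s,\infty)}(y)$, so that $y^{2}\geq s^{2}p$. The difference between $(1+s^{2}TpT^{*})^{-1}$ and $(1+s^{2}TT^{*})^{-1}$ has norm at most one and rank at most $\tau(1-p)$. Hence
\[
\Theta(Ty)\leq\tau\bigl((1+s^{2}TpT^{*})^{-1}\bigr)\leq\tau(1-p)+s^{-2}\Theta(T).
\]
Choosing first $s$ and then $w$, we can make $\Theta(T_{w}y)$ arbitrarily small. Let $x$ be the minimizer. Take the real part of $E^{*}x$ and approximate it by a smooth cocycle, using Lemma \ref{lem:dense}.
\end{proof}

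\begin{thm}\label{thm:absorb}
There is a trace-preserving isomorphism $\Cr(\Gamma)\cong\Cr(\Gamma)*Q$.
\end{thm}

\begin{proof}
Put $A=\Cr(\Gamma)$. We first treat a single cone. Given $\epsilon>0$, take $w$ and $c$ from Lemma \ref{lem:small}. Let $\alpha$ be the automorphism of $A*\Cone*Q$ obtained by composing the time-one flows for $h=\pi X$ and $h=\pi Y$. By Corollary \ref{cor:flow},
\[
\|\alpha(a_{j})-a_{j}\|\leq6\pi\epsilon,\qquad\|\alpha(w)-zw\|\leq6\pi\epsilon .
\]
Proposition \ref{prop:cone} gives an automorphism $\beta$ that fixes $A*Q$ and sends $z$ to $zw^{-1}$. It plays the part of the Nielsen move in \cite{OpenAI}. The composition $\theta=\beta\alpha$ satisfies
\begin{equation}\label{eq:pull}
\|\theta(a_{j})-a_{j}\|\leq6\pi\epsilon,\qquad\|\theta(w)-z\|\leq6\pi\epsilon .
\end{equation}
So $\theta$ nearly fixes any prescribed finite subset of $A$, while $z$ nearly lies in $\theta(A)$.

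We now verify the hypothesis of Theorem \ref{thm:shl}(1) for $A\subset A*Q$. We may assume that $\zeta$ is a polynomial in $S_{1},\dots,S_{k}$ and in the given finite set $E\subset A$, after enlarging $E$. Regard $C^{*}(S_{k+1},S_{k+2})$ and $C^{*}(S_{k+3},S_{k+4})$ as cones, and apply Theorem \ref{thm:shl}(3). We obtain a decomposition
\[
Q=\Cone_{1}*\Cone_{2}*Q',\qquad Q'\cong Q,
\]
where $(\Cone_{j},z_{j})$ are cones and $S_{1},\dots,S_{k}\in C^{*}(z_{1},z_{2})$. Thus $\zeta$ is close to a $*$-polynomial $P(E,z_{1},z_{2})$.

By (\ref{eq:pull}) there is an automorphism $\theta_{1}$ that fixes $\Cone_{2}$, nearly fixes $E$, and sends some $w_{1}\in\Gamma$ close to $z_{1}$. Next choose $\theta_{2}$ that nearly fixes $E\cup\{w_{1}\}$ and sends some $w_{2}\in\Gamma$ close to $z_{2}$. Then $\theta=\theta_{1}\theta_{2}$ nearly fixes $E$, and $\theta(w_{j})$ is close to $z_{j}$ for $j=1,2$. The errors can be chosen after $P$. Therefore $\theta(P(E,w_{1},w_{2}))$ is as close to $\zeta$ as we wish.
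\end{proof}

\section{Classification and consequences}\label{sec:classification}

\begin{prop}\label{prop:smith}
Let $\rho:\Z^{m}\to\Z^{n}$ send the $j$-th basis vector to the image of $r_{j}$ in the abelianization of $\F_{n}$. The isomorphism class of $\mathcal{M}(n;r_{1},\dots,r_{m})$ depends only on the isomorphism classes of $\ker\rho$ and $\operatorname{coker}\rho$.
\end{prop}

\begin{proof}
Any one of the cells may be attached last. By Lemma \ref{lem:null}(2) and Lemma \ref{lem:cells}(1), the algebra therefore depends only on $\rho$. We may permute the cells, and by Lemma \ref{lem:cells}(3) we may invert a relator. That statement also shows that $r_{i}\in\Uoo$ once its cell has been attached. So we may replace $r_{j}$ by $r_{i}r_{j}$ when $i\neq j$. These moves generate $GL_{m}(\Z)$. Automorphisms of $\F_{n}$ give the action of $GL_{n}(\Z)$. Finally, Lemma \ref{lem:cells}(4) shows that $\rho$ and $\rho\oplus\mathrm{id}_{\Z}$ give isomorphic algebras. By the Smith normal form, two maps with isomorphic kernels and isomorphic cokernels are related by these operations.
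\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is clear.

The groups belong to $\mathscr{H}$, so they have finite two-dimensional classifying spaces. The Baum--Connes conjecture holds for hyperbolic groups \cite{MY}. It gives
\[
K_{0}(\Cr(\Gamma))\cong\Z\oplus H_{2}(\Gamma,\Z),\qquad K_{1}(\Cr(\Gamma))\cong H_{1}(\Gamma,\Z),
\]
and likewise for $\Lambda$. Since $H_{2}$ is finitely generated and free, (2) implies (3).

Assume (3). Theorems \ref{thm:absorb} and \ref{thm:model} give
\[
\Cr(\Gamma)\cong\Cr(\Gamma)*Q\cong\mathcal{M}(n;r_{1},\dots,r_{m})
\]
for a hierarchical presentation of $\Gamma$. The presentation is aspherical, so $\operatorname{coker}\rho=H_{1}(\Gamma,\Z)$ and $\ker\rho=H_{2}(\Gamma,\Z)$. The same holds for $\Lambda$, and Proposition \ref{prop:smith} gives (1).
\end{proof}

\begin{cor}
Let $\Gamma\in\mathscr{H}$ be non-elementary.
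\begin{enumerate}
\item For $n\geq2$, $\Cr(\Gamma)\cong\Cr(\F_{n})$ if and only if $H_{1}(\Gamma,\Z)\cong\Z^{n}$ and $H_{2}(\Gamma,\Z)=0$.
\item For $g\geq2$, $\Cr(\Gamma)\cong\Cr(\pi_{1}\Sigma_{g})$ if and only if $H_{1}(\Gamma,\Z)\cong\Z^{2g}$ and $H_{2}(\Gamma,\Z)\cong\Z$.
\end{enumerate}
\end{cor}

This gives the examples of the introduction. An amalgam of two finitely generated free groups along $u=v$ is hyperbolic if $u$ is not a proper power \cite{BF}, and it then lies in $\mathscr{H}$. If $u$ and $v$ are products of commutators, then $H_{1}$ is free on the generators and $H_{2}=\Z$. The group
\[
\langle a,b,c\mid a^{2}b^{2}c^{3}\rangle=\langle a,b\rangle*_{a^{2}b^{2}=c^{-3}}\langle c\rangle
\]
has $H_{1}=\Z^{2}$ and $H_{2}=0$. The Whitehead graph of its relator is a hexagon, so the relator lies in no proper free factor of $\F_{3}$. The group is therefore freely indecomposable \cite[Proposition II.5.13]{LS}, and hence one-ended.

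\begin{rem}
Since $W^{*}(\Cone)=W^{*}(z)*W^{*}(x)$, at the von Neumann algebra level a cone only adds a free Haar unitary. All the algebras $\mathcal{M}(n;r_{1},\dots,r_{m})$ thus generate $L(\F_{\infty})$. So $L(\Gamma)\cong L(\F_{\infty})\cong L(\F_{2})$ for every non-elementary $\Gamma\in\mathscr{H}$. For orientable surface groups, this is the theorem of \cite{ShlFuchsian} combined with \cite{OpenAI}.
\end{rem}

\begin{rem}
We leave two questions open. First, Proposition \ref{prop:periods} holds in conformal dimension less than two, but Theorem \ref{thm:model} needs cyclic splittings. We do not know whether Theorem \ref{thm:main} holds throughout that larger range. Second, we do not know whether the algebras classified here are reduced free products of nuclear algebras. The test case is whether $\Cr(\pi_{1}\Sigma_{2})$ is isomorphic to $\Cr(\Z^{2}*\F_{2})$, which has the same $K$-theory.
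\end{rem}

\end{document}
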